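# When is Laplace inference valid? A dimension-free expansion and sharp thresholds for crossed random effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the error of Laplace approximations of every order, and of their scores, in latent Gaussian models with log-concave likelihood. The latent dimension is unrestricted. We then treat logistic and Poisson mixed models with any fixed number of crossed factors on sparse designs. Let the largest factor have $n$ levels, each observed about $d$ times. The exact maximum likelihood estimator is asymptotically normal when $d$ is any positive power of the sample size, and the order-$k$ Laplace estimator lies within $d^{-k-1+o(1)}$ of it. Ordinary Laplace inference is therefore valid above $d=n^{1/3}$, and above $d=n^{1/4}$ when there are no covariates. Both exponents are sharp.

## 1. Introduction

Ogden (2017) showed that inference with an approximate likelihood is first-order correct if the error in the score is small enough. For the Laplace approximation in a one-parameter model with $n$ independent clusters of size $d$, she found that $d\gg n^{1/4}$ suffices. That likelihood is a product of one-dimensional integrals and can be computed by quadrature. The Laplace approximation, which underlies lme4, glmmTMB and INLA, is most needed when the integral does not factorize. The standard example is crossed random effects.

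**Previous results on the approximation.**

- Shun and McCullagh (1995) gave a formal series for the error.
- Ogden (2021) bounded each term of that series under a row-sum condition, which she verified for nested models. Termwise bounds do not control the remainder of a series that may diverge. She left open the analysis of the score when parameters are estimated at different rates.
- Stringer and Bilodeau (2022) treat independent clusters.
- Katsevich and Katsevich (2026) prove expansions of all orders when the dimension is small compared with the large parameter in the exponent. Here that means $n\ll d$, whereas sparse designs have $d\ll n$.

**Previous results on the exact likelihood.** For independent clusters, see Jiang, Wand and Bhaskaran (2022) and Gao, Mo and Lyu (2026). For crossed effects with Gaussian responses, see Lyu, Sisson and Welsh (2024) and Jiang, Wand and Ghosh (2024). For crossed effects with non-Gaussian responses, Jiang (2013) proved consistency and Jiang (2025) proved asymptotic normality. As far as I know, these crossed limit theorems concern fully observed two-way arrays, and none covers the Laplace estimator. Working with sparse designs, Bellio et al. (2025) name the rate of convergence of estimators as a main open question.

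**What is new.**

1. Theorem 1 bounds the remainder at every order, for both the log-likelihood and the score, in arbitrary dimension.
2. Theorem 2 gives the first-order theory of exact and Laplace inference, frequentist and Bayesian, for sparse multiway crossed designs.
3. Theorem 3 shows that the thresholds for the ordinary Laplace approximation are sharp, and finds the intercept bias explicitly in the Poisson case.

## 2. Results

### 2.1 A dimension-free expansion

Consider
$$\ell(\theta)=\log\int e^{-g(v)}dv,\qquad g(v)=\sum_{a=1}^Nf_a(\eta_a)+q_\theta(v),\qquad \eta=o_\theta+Zv .$$
Here $e^{-q_\theta}$ is a nondegenerate Gaussian density with precision $Q$, and $q_\theta,o_\theta$ are smooth in $\theta$. Each $f_a$ is smooth and convex, and each of its derivatives is $O(e^{|x|})$.

Let $\hat v$ minimize $g$, and let $\hat\eta=o_\theta+Z\hat v$. Put
$$W=\operatorname{diag}f_a''(\hat\eta_a),\qquad H=Z^\top WZ+Q,\qquad K=ZH^{-1}Z^\top .$$
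The Laplace approximation is $\ell_1=-g(\hat v)-\frac12\log\det(H/2\pi)$. To define higher orders, set
$$U_a(t,x)=\frac{f_a(\hat\eta_a+tx)-f_a(\hat\eta_a)-txf_a'(\hat\eta_a)}{t^2}-\frac{W_ax^2}{2},$$
$$F(t)=\log\mathbb E\exp\Big\{-\sum_aU_a(t,\xi_a)\Big\},\qquad \xi\sim \mathcal N(0,K).$$
Then $F$ is even, $F(0)=0$ and $F(1)=\ell-\ell_1$. The order-$k$ approximation is
$$\ell_k=\ell_1+\sum_{j=1}^{k-1}E_j,\qquad E_j=F^{(2j)}(0)/(2j)!.$$
The $E_j$ are the terms of the Shun–McCullagh series. By Wick's formula, each is an explicit sum of polynomially many terms. Evaluating derivatives at $\hat\eta$,
$$E_1=-\tfrac18\sum_af_a^{(4)}K_{aa}^2+\sum_{a,b}f_a^{(3)}f_b^{(3)}\big(\tfrac18K_{aa}K_{ab}K_{bb}+\tfrac1{12}K_{ab}^3\big).\tag{1}$$

**Theorem 1.** *There is a universal $\kappa_0>0$, and for each $k\ge1$ a constant $C_k$ depending only on $k$, such that the following holds. Suppose that at a given $\theta$,*
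$$|f_a^{(j)}(\hat\eta_a+x)|\le B_ae^{|x|}\qquad(3\le j\le2k+3,\ x\in\mathbb R).\tag{2}$$
*Let $B=\sum_aB_a$, $\varepsilon\ge\max_aK_{aa}$ and $A\ge\max\{1,\max_a\sum_b|K_{ab}|B_b\}$. If $\kappa:=A\sqrt\varepsilon\le\kappa_0$, then*
$$|\ell-\ell_k|\le C_kB\varepsilon\kappa^{2k}.$$
*Let a dot denote a directional derivative in $\theta$. If also $|\dot{\hat\eta}_a|\le\gamma$, $|\dot K_{aa}|\le\gamma\varepsilon$ and $\sum_b|\dot K_{ab}|B_b\le\gamma A$ for all $a$, then*
$$|\dot\ell-\dot\ell_k|\le C_k\gamma B\varepsilon\kappa^{2k}.$$

The theorem is deterministic, and $B,\varepsilon,A,\gamma$ can be computed from the Laplace fit. It does not require the joint posterior of $v$ to be close to a Gaussian in total variation.

### 2.2 Crossed random effects

There are $R$ factors, and factor $r$ has $n_r$ levels. Observation $a\in\{1,\dots,N\}$ has level $i_r(a)$ of factor $r$. Different factors have disjoint sets of levels. The effects $u_i$ are independent, with law $\mathcal N(0,\sigma_r^2)$ for $i$ in factor $r$. Given $u$, the responses are independent with natural parameters
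$$\eta_a=\mu+x_a^\top\beta+\sum_{r=1}^Ru_{i_r(a)}.$$
They are Bernoulli, with $\psi(\eta)=\log(1+e^\eta)$, or Poisson, with $\psi(\eta)=e^\eta$. Thus $f_a(\eta)=\psi(\eta)-y_a\eta$. Let $X$ be the covariate matrix and $Z$ the 0–1 incidence matrix of observations and levels.

The parameter is $\theta=(\beta,\tau)\in\mathbb R^p\times\mathcal T$, where $\tau=(\mu,\sigma_1,\dots,\sigma_R)$ and $\mathcal T\subset\mathbb R\times(0,\infty)^R$ is a compact box. The numbers $R\ge1$, $p\ge0$ and the interior true value $\theta_0$ are fixed as $N\to\infty$. Put
$$n=\max_rn_r,\qquad d=N/n.$$

Choose an observation uniformly at random. Let $\lambda$ be the largest correlation between a function of its level in one factor and a function of its level in another, with $\lambda=0$ if $R=1$. We assume the following for some $c>0$.

- **(A1)** $\min_rn_r\to\infty$ and $d\ge N^c$. Each level $i$ of factor $r$ occurs $d_i\asymp N/n_r$ times.
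- **(A2)** Either $\lambda\le N^{-c}$, or $R=2$ and $\lambda\le1-c$.
- **(A3)** The entries of $X$ are bounded, and $|X\beta-Zv|^2\ge cN|\beta|^2$ for all $\beta,v$.

Complete designs have $\lambda=0$. If levels are assigned independently and uniformly, with $d\ge N^c$, then (A2) holds with probability tending to one by the matrix Bernstein inequality. Likewise (A3) holds for bounded i.i.d. covariates with nonsingular covariance. The $n_r$ may grow at different rates.

Let $\eta^*$ be the realized linear predictor, and let $V=\sum_r\sigma_r^2/n_r$. Define
$$\beta^\top J_\beta\beta=\min_v\sum_a\psi''(\eta_a^*)(X\beta-Zv)_a^2,\qquad J=\operatorname{diag}\Big(J_\beta,\frac1V,\frac{2n_1}{\sigma_1^2},\dots,\frac{2n_R}{\sigma_R^2}\Big)\Big|_{\theta_0}.$$
Let $\hat\theta$ maximize $\ell$ and let $\tilde\theta_k$ maximize $\ell_k$. For $\ell$ and $\ell_1$ the maximum is global. For $k\ge2$ we restrict $\ell_k$ to $|\beta-\tilde\beta_1|\le d^{-1/4}/2$. Posteriors use any fixed bounded prior density that is continuous and positive at $\theta_0$.

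We write $Y\lesssim b$, or $Y=\tilde O(b)$, if $\Pr(|Y|\le N^{c}b)\to1$ for every $c>0$. The event is understood to hold simultaneously for all indices and parameter values under discussion.

**Theorem 2.** *Assume (A1)–(A3) and fix $k\ge1$.*

*(a) We have $J^{1/2}(\hat\theta-\theta_0)\Rightarrow\mathcal N(0,I)$ and $2\{\ell(\hat\theta)-\ell(\theta_0)\}\Rightarrow\chi^2_{p+R+1}$. The exact posterior is at total variation distance $o_p(1)$ from $\mathcal N(\hat\theta,J^{-1})$.*

*(b) $|\tilde\theta_k-\hat\theta|\lesssim d^{-k-1}$.*

*(c) Suppose that for some $c>0$, either $d^{2k+1}\ge nN^c$, or $p=0$ and $d^{2k+2}\ge nN^c$. Then $J^{1/2}(\tilde\theta_k-\hat\theta)=o_p(1)$. The exact and approximate likelihood ratio statistics for any hypothesis containing $\theta_0$ differ by $o_p(1)$. The exact and approximate posteriors are at total variation distance $o_p(1)$.*

Thus, under (A1)–(A3), some fixed order $k$ always reproduces exact inference to first order. Wald regions may use the plug-in $\hat J$ computed from $\tilde\theta_k$ and $\hat\eta(\tilde\theta_k)$, because (9) below gives $J^{-1/2}\hat JJ^{-1/2}\to I$ in probability.

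**Theorem 3.** *Assume in addition that $R\ge2$, that all $n_r\asymp n$, and that any two distinct levels occur together at most $N^{o(1)}$ times.*

*(a) In the Poisson model, with or without covariates, let $Y_i$ be the total count at level $i$. Then*
$$\tilde\mu_1-\hat\mu=\frac{1+o_p(1)}{12}\sum_{r=1}^R\frac1{n_r}\sum_{i\text{ in factor }r}Y_i^{-2},$$
*which has exact order $d^{-2}$ in probability. Moreover, $J^{1/2}(\tilde\theta_1-\hat\theta)=o_p(1)$ if and only if $d/n^{1/4}\to\infty$.*

*(b) In the logistic model, take a simple $(d/2)$-regular bipartite graph on $n+n$ levels. Observe each edge twice, once with $x=1$ and once with $x=-1$. Let $\mu_0=0$, $\beta_0\ne0$ and $\sigma_{01}=\sigma_{02}=\sigma$, where $\sigma>0$ is a constant that is sufficiently small in terms of $\beta_0$. Then $|\tilde\beta_1-\hat\beta|$ has exact order $d^{-2}$ in probability. Moreover, $J^{1/2}(\tilde\theta_1-\hat\theta)=o_p(1)$ if and only if $d/n^{1/3}\to\infty$.*

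### 2.3 Tools

We use two published inequalities.

- **Borell (1974).** There is a universal $c>0$ such that $\mathbb E\exp\{c|\xi|/(\mathbb E\xi^2)^{1/2}\}\le2$ for every nonzero linear functional $\xi$ of a log-concave random vector.
- **Brascamp and Lieb (1976).** Under a density proportional to $e^{-g}$ with $\nabla^2g\succ0$, we have $\operatorname{Var}G\le\mathbb E[\nabla G^\top(\nabla^2g)^{-1}\nabla G]$.

Justifying a perturbation series by repeated Gaussian integration by parts is an idea from constructive field theory; see Dimock (1974). The use of row sums follows Ogden (2021). The random-walk argument in Lemma 4 is familiar from electrical flows on expanders (Kelner and Maymounkov, 2011).

## 3. Proof of Theorem 1

Let $\langle\cdot\rangle_t$ denote expectation under the density proportional to
$$\exp\Big\{-\tfrac12w^\top Hw-\sum_aU_a(t,\xi_a)\Big\},\qquad\xi=Zw.$$
This function is log-concave and is at most $e^{-w^\top Qw/2}$. Differentiating in $t$ or $\theta$ introduces factors of at most exponential growth. Hence $F$ is jointly smooth in $(t,\theta)$, and integration by parts gives, for polynomial $G$,
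$$\langle\xi_aG(\xi)\rangle_t=\sum_bK_{ab}\langle\partial_bG-G\,U_b'\rangle_t.\tag{3}$$
Primes on $U$ denote derivatives in $x$. Throughout, $0\le t\le1$. Note that $|K_{ab}|\le\varepsilon$ and $\sqrt\varepsilon\le\kappa$.

**Step 1: every coordinate is small.** Let $M(t)=\max_a\langle\xi_a^2\rangle_t$. This is continuous, and $M(0)\le\varepsilon$. Suppose $M(t)\le4\varepsilon$. For small $\kappa_0$, Borell's and Hölder's inequalities give
$$\langle e^{c|\xi_a|/\sqrt\varepsilon}\rangle_t\le2,\qquad\langle|\xi_{a_1}\cdots\xi_{a_m}|e^{|\xi_a|+|\xi_b|}\rangle_t\le C_m\varepsilon^{m/2}.\tag{4}$$
By (2), $|U_b'|\le B_b\xi_b^2e^{|\xi_b|}$. Taking $G=\xi_a$ in (3) therefore gives
$$M(t)\le\varepsilon+CA\varepsilon^{3/2}=\varepsilon(1+C\kappa)\le2\varepsilon.$$
By continuity, $M$ never reaches $4\varepsilon$. So (4) holds for all $t\in[0,1]$.

**Step 2: every moment has an expansion.** For a function $\phi$ on $[0,1]$, let $[\phi]_s$ be the infimum of those $S$ for which $|\phi(t)-P(t)|\le St^s$ for some polynomial $P$ of degree less than $s$. When $s=0$, take $P=0$. This is a seminorm, and $[t^j\phi]_s\le[\phi]_{s-j}$ for $j\le s$. If $\phi$ is smooth, $P$ must be its Taylor polynomial at zero.

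We claim that for all $m\ge0$ and $0\le s\le2k$,
$$[\langle\xi_{a_1}\cdots\xi_{a_m}\rangle_t]_s\le C_{m,s}\,\varepsilon^{m/2}\kappa^s.\tag{5}$$
We use induction on $s$ and, for fixed $s$, on $m$. The case $s=0$ is (4), and the case $m=0$ is trivial.

Otherwise write the monomial as $\xi_aG$ and apply (3). The terms $K_{ab}\partial_bG$ give at most $m-1$ monomials of degree $m-2$, each with coefficient at most $\varepsilon$ in absolute value. The inner induction covers them. For the other terms, expand
$$U_b'=\sum_{j=1}^{s-1}t^j\frac{f_b^{(j+2)}(\hat\eta_b)}{(j+1)!}\xi_b^{j+1}+O\big(B_bt^s|\xi_b|^{s+1}e^{|\xi_b|}\big).$$
Multiply by $K_{ab}G$ and sum over $b$. By the outer induction, term $j$ contributes at most $CA\varepsilon^{(m+j)/2}\kappa^{s-j}$. By (4), the remainder contributes the same bound with $j=s$. Since $A\varepsilon^{j/2}\le\kappa^j$ for $j\ge1$, (5) follows.

**Step 3: the log-likelihood.** Say that $\Phi$ has *degree $m$ and size $S$ to order $s$* if
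$$\Phi=\sum_{j=0}^{s-1}t^jP_j(\xi_a,\xi_b)+O\big(St^s(|\xi_a|+|\xi_b|)^{m+s}e^{|\xi_a|+|\xi_b|}\big),$$
where $P_j$ is a homogeneous polynomial of degree $m+j$ with coefficients $O(S)$. In that case (4) and (5) give
$$[\langle\Phi\rangle_t]_s\le CS\varepsilon^{m/2}\kappa^s.$$
By (2) and Taylor's theorem:

- $t\partial_tU_a$ and $\partial U_a/\partial\hat\eta_a$ have degree 2 and size $B_a$ to order $2k$;
- $U_a''$ has degree 0 and size $B_a$ to order $2k$;
- $t^{-2}U_a'U_b'$ has degree 4 and size $B_aB_b$ to order $2k-2$.

Since $tF'(t)=-\sum_a\langle t\partial_tU_a\rangle_t$, we get $[tF']_{2k}\le CB\varepsilon\kappa^{2k}$. Dividing by $t$ and integrating over $[0,1]$ proves the first bound.

**Step 4: the score.** Differentiation in $\theta$ gives
$$\dot F=-\sum_a\dot{\hat\eta}_a\Big\langle\frac{\partial U_a}{\partial\hat\eta_a}\Big\rangle_t-\tfrac12\operatorname{tr}\big\{\dot H(\langle ww^\top\rangle_t-H^{-1})\big\}.$$
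Two integrations by parts give
$$\langle ww^\top\rangle_t-H^{-1}=H^{-1}Z^\top\langle U'U'^\top-\operatorname{diag}U''\rangle_tZH^{-1}.$$
Since $\dot K=-ZH^{-1}\dot HH^{-1}Z^\top$,
$$\dot F=-\sum_a\dot{\hat\eta}_a\Big\langle\frac{\partial U_a}{\partial\hat\eta_a}\Big\rangle_t-\tfrac12\sum_a\dot K_{aa}\langle U_a''\rangle_t+\tfrac12\sum_{a,b}\dot K_{ab}\langle U_a'U_b'\rangle_t.$$
Step 3 and the inequality $A\varepsilon\le\kappa^2$ now give
$$[\dot F]_{2k}\le C\gamma B(\varepsilon\kappa^{2k}+A\varepsilon^2\kappa^{2k-2})\le C\gamma B\varepsilon\kappa^{2k}.$$
The Taylor polynomial of $\dot F$ is $\sum_{j<k}\dot E_jt^{2j}$. Setting $t=1$ proves the second bound. ∎

## 4. The approximation error in crossed designs

From now on, $\|\cdot\|$ is the maximum norm for vectors and the maximum absolute row sum for matrices. Let $D=\operatorname{diag}(d_i)$, so that $\|Z\|=R$, $\|D^{-1}Z^\top\|=1$ and $\operatorname{tr}D=RN$. In both response families,
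$$|\psi^{(j)}|\le C_j\psi''\quad(j\ge3),\qquad e^{-|x|}\le\psi''(\eta+x)/\psi''(\eta)\le e^{|x|}.$$

Write $\partial_j=\partial/\partial\theta_j$, and let $\nabla$ without a subscript act on $v$. Set $\nu_j=N$ for coordinates of $\beta$, $\nu_j=n_r$ for $\sigma_r$, and $\nu_j=\min_rn_r$ for $\mu$. Finally, put
$$\delta=d^{-1/4},\qquad\Theta_N=\{|\beta-\beta_0|\le\delta\}\times\mathcal T.$$

### 4.1 A convenient latent vector

Both $\ell$ and $\ell_k$ depend on the latent model only through the law of $\eta$. Indeed, this law determines $\hat\eta$, and if $\Sigma$ is its covariance, then $K=(I+\Sigma W)^{-1}\Sigma$ and $\det(Q^{-1}H)=\det(I+\Sigma W)$. We use this freedom to put a strong prior on the kernel of $Z$.

Let $\bar v_r$ be the average of $v$ over factor $r$, let $v_r^\circ$ be the centred subvector, and let $\bar v_+=\sum_r\bar v_r$. Take $\eta=X\beta+Zv$ and $q_\tau=q^0+q_\tau^1+\text{const}$, where
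$$q^0=\frac N2\sum_{r\ge2}\bar v_r^2,\qquad q_\tau^1=\sum_r\Big\{\frac{|v_r^\circ|^2}{2\sigma_r^2}+(n_r-1)\log\sigma_r\Big\}+\frac{(\bar v_+-\mu)^2}{2V}+\frac12\log V.$$
The vector $Zv$ depends only on the $v_r^\circ$ and $\bar v_+$, so it has the law of $\mu\mathbf 1+Zu$. We may therefore assume that $\eta^*=X\beta_0+Zv^*$ with $v^*\sim e^{-q_{\tau_0}}$. The coordinates of $v^*$ have bounded means and variances, so $\mathbb Ee^{C\|v^*\|}=N^{o(1)}$ for each fixed $C$.

Write $Q=Q^0+Q^1$ accordingly. We will use the following *shifting argument*. By adding a constant to each factor, with the constants summing to zero, we can make $Q^0v=0$ without changing $Zv$, $q^1(v)$ or $Q^1v$.

Both $1/V$ and its derivatives are $O(\min_rn_r)$. Direct differentiation then gives, for coordinates $j,l$ of $\tau$,
$$\begin{gathered}\|D^{-1}Q^0\|+\|Q^1\|\le C,\qquad\|\nabla q^1(v)\|\le C(1+\|v\|),\qquad\|D^{-1}\partial_jQ\|\le C\nu_j/N,\\
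\|D^{-1}\nabla\partial_jq\|\le C(1+\|v\|)\frac{\nu_j}N,\qquad\|D^{-1}\nabla\partial_j\partial_lq\|\le C(1+\|v\|)\frac{\nu_j\wedge\nu_l}N.\end{gathered}\tag{6}$$

### 4.2 The inverse Hessian

**Lemma 4.** *Let $W$ be any diagonal matrix with entries in $[1/L,L]$, and let $H_0=Z^\top WZ+Q^0$. For large $N$,*
$$\|H_0^{-1}D\|\le CL^C\log N.\tag{7}$$

*Proof.* Put $\|v\|_\pi^2=v^\top Dv/N$. On factor $r$, write $v=c_r+z$, where $z$ has $d_i$-weighted mean zero. Then
$$|Zv|^2/N\ge\Big(\sum_rc_r\Big)^2+\{1-(R-1)\lambda\}\|z\|_\pi^2,\qquad|\bar v_r-c_r|\le C\|z\|_\pi.$$
It follows that $Z^\top Z+Q^0\succeq cD$.

Now let $H_0x=Dh$ with $\|h\|\le1$. The last inequality gives $\|x\|_\pi\le CL$, and hence $\|D^{-1}Q^0x\|\le CL$. Write $Z^\top WZ=\Omega(I+T)$, where $\Omega$ is its diagonal part. The matrix $T$ is nonnegative with row sums $R-1$, and
$$(I+T)x=h',\qquad\|h'\|\le CL^2.$$

Suppose first that $\lambda\le N^{-c}$. Let $T_1$ be the matrix $T$ for $W=I$, so that $T\le L^2T_1$ entrywise. The matrix $T_1$ preserves the space of vectors that are constant on each factor. It also preserves the $\pi$-orthogonal complement of that space, where its $\pi$-norm is at most $(R-1)\lambda$. Since $\|\cdot\|\le\sqrt N\|\cdot\|_\pi$, comparing $|T^mx|$ entrywise with $L^{2m}T_1^m|x|$ gives
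$$\|T^mx\|\le L^{2m}(R-1)^m(1+\sqrt N\lambda^m)\|x\|_\pi.$$
Fix an integer $m\ge1/(2c)$. The identity $x=\sum_{j<m}(-T)^jh'+(-T)^mx$ now gives (7).

Suppose instead that $R=2$ and $\lambda\le1-c$. Change the signs of $x$ and $h'$ on the second factor. The equation becomes $(I-P)x=h'/2$, where $P=(I+T)/2$ is a lazy reversible Markov matrix. Comparing Dirichlet forms with the case $W=I$ shows that its spectral gap is at least $cL^{-2}$. Its stationary probabilities are at least $1/(2NL^2)$. Hence $\|P^mx\|\le2L\|x\|_\pi$ for $m=\lceil CL^2\log(NL)\rceil$. The identity $x=\frac12\sum_{j<m}P^jh'+P^mx$ gives (7). ∎

If $\|W\|+\|W^{-1}\|\lesssim1$, then $\|H_0^{-1}Q^1\|\lesssim1/d$. A Neumann series for the inverse of $H=H_0+Q^1$ gives
$$\|H^{-1}D\|\lesssim1,\qquad H^{-1}\preceq\tilde O(1)D^{-1}.\tag{8}$$
The second bound holds because $D^{1/2}H^{-1}D^{1/2}$ is similar to $H^{-1}D$.

### 4.3 The mode, the posterior and the score

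Let $\langle\cdot\rangle$ denote expectation under the posterior of $v$ at $\theta$.

**Proposition 5.** *Uniformly on $\Theta_N$, for fixed $m$ and $k$,*
$$\|\hat v-v^*\|+\|\hat\eta-\eta^*\|\lesssim\delta,\qquad\langle\|v-v^*\|^me^{m\|v-v^*\|}\rangle\lesssim\delta^m,\tag{9}$$
$$|\ell_k-\ell|\lesssim Nd^{-k-1},\qquad|\partial_j(\ell_k-\ell)|\lesssim\nu_jd^{-k-1}.\tag{10}$$

*Proof.* The weights $\psi''(\eta_a^*)$ and their reciprocals are $\tilde O(1)$. Bernstein's inequality, applied conditionally on $v^*$, gives
$$\|D^{-1}Z^\top\{y-\psi'(\eta^*)\}\|\lesssim d^{-1/2}.\tag{11}$$
Also $\bar v_r^*=O_p(N^{-1/2})$ for $r\ge2$. Together with (6), this gives $\|D^{-1}\nabla g(v^*)\|\lesssim\delta$.

Consider the map $w\mapsto w-\nabla^2g(v^*)^{-1}\nabla g(v^*+w)$. By (8), its value at zero is $\tilde O(\delta)$, and its derivative is $\tilde O(\|w\|)$ for $\|w\|\le1$. With probability tending to one, it maps the ball $\|w\|\le\sqrt\delta$ into itself with Lipschitz constant at most $1/2$. Its fixed point is $\hat v-v^*$, which proves the first part of (9).

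Thus (8) holds at the mode. Consequently $\|K\|\lesssim1$, and the entries of $K$ and $H^{-1}$ are $\tilde O(1/d)$. Theorem 1 applies with $B_a=C_kW_a$, $B\lesssim N$, $A\lesssim1$ and $1/d\le\varepsilon\lesssim1/d$.

Append to $Z$ the rows of the identity matrix, with $f_a=0$ and $B_a=0$. This leaves the posterior unchanged, and by (8) it preserves the bounds on $A$ and $\varepsilon$. Then (4) at $t=1$ gives $\langle e^{c|v_i-\hat v_i|/\sqrt\varepsilon}\rangle\le2$ for every $i$. A union bound proves the second part of (9).

Finally, put $\gamma_j=\nu_j/N$. Implicit differentiation gives $\partial_j\hat v=-H^{-1}Z^\top WX_j$ for coordinates of $\beta$, where $X_j$ is a column of $X$. For coordinates of $\tau$ it gives $\partial_j\hat v=-H^{-1}(\nabla\partial_jq)(\hat v)$. Moreover,
$$\partial_jK=-Z(H^{-1}D)(D^{-1}\partial_jH)(H^{-1}D)(D^{-1}Z^\top),$$
and each column of $D^{-1}Z^\top$ has norm $O(1/d)$. By (6) and (8),
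$$\|\partial_j\hat v\|+\|\partial_j\hat\eta\|+\|D^{-1}\partial_jH\|+\|\partial_jK\|\lesssim\gamma_j,\qquad|\partial_jK_{ab}|\lesssim\gamma_j/d.\tag{12}$$
So we may take $\gamma\lesssim\gamma_j$ in Theorem 1, which gives (10). ∎

## 5. The exact likelihood

We compare $\ell$ with $\ell^\circ(\tau)=-q_\tau(v^*)$, the log-likelihood for $\tau$ if the effects were observed.

For any $v$, put $W(v)=\operatorname{diag}\psi''(X\beta_0+Zv)$ and let $H_0(v)$ be the corresponding matrix in Lemma 4. Define
$$\Gamma(v)=H_0(v)^{-1}Z^\top W(v)X,\qquad\tilde X(v)=X-Z\Gamma(v).$$
The columns of $\Gamma$ solve weighted least squares problems with penalty $Q^0$. The shifting argument therefore gives
$$Q^0\Gamma(v)=0,\qquad Z^\top W(v)\tilde X(v)=0.\tag{13}$$
A star denotes evaluation at $v^*$. Then $J_\beta=\tilde X^{*\top}W^*\tilde X^*$, and the entries of $\Gamma^*$ and $\tilde X^*$ are $\tilde O(1)$. Put
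$$S=\tilde X^{*\top}\{y-\psi'(\eta^*)\}.$$

**Proposition 6.** *Let $j,l$ be coordinates of $\tau$. Uniformly on $\Theta_N$,*
$$\begin{gathered}|\partial_j(\ell-\ell^\circ)|\lesssim\delta\nu_j,\qquad|\partial_j\partial_l(\ell-\ell^\circ)|\lesssim\delta(\nu_j\wedge\nu_l),\\
|\partial_j\nabla_\beta\ell|\lesssim\nu_j,\qquad\|\nabla_\beta^2\ell+J_\beta\|\lesssim\delta N.\end{gathered}\tag{14}$$
*At $\theta_0$,*
$$|\partial_j(\ell-\ell^\circ)|\lesssim\delta\sqrt{\nu_j},\qquad|\nabla_\beta\ell-S|\lesssim\delta\sqrt N.\tag{15}$$

*Proof.* We have $\nabla^2g(v)\succeq e^{-R\|v-\hat v\|}H$. The Brascamp–Lieb inequality, (8) and (9) therefore bound posterior variances by
$$\operatorname{Var}G\lesssim N\langle\|D^{-1}\nabla G\|^4\rangle^{1/2}.\tag{16}$$

*Proof of (14).* In the likelihood integral, substitute $v=w-\Gamma^*(\beta-\beta_0)$, treating $\Gamma^*$ as a fixed matrix. Let $\Lambda(\theta,w)$ be the resulting log-integrand. Then
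$$\nabla_\theta\ell=\langle\nabla_\theta\Lambda\rangle,\qquad\nabla_\theta^2\ell=\langle\nabla_\theta^2\Lambda\rangle+\operatorname{Var}(\nabla_\theta\Lambda),$$
where
$$\nabla_\beta\Lambda=\tilde X^{*\top}\{y-\psi'(\eta)\}+\Gamma^{*\top}\nabla q(v),\qquad\partial_j\Lambda=-\partial_jq(v).$$
By (13), the $v$-gradient of $\nabla_\beta\Lambda$ is
$$-Z^\top\{\operatorname{diag}\psi''(\eta)-W^*\}\tilde X^*+Q^1\Gamma^*.$$
So (6), (9) and (16) give
$$\|\operatorname{Var}(\nabla_\beta\Lambda)\|\lesssim N\delta^2,\qquad\operatorname{Var}(\partial_jq)\lesssim\nu_j^2/N.\tag{17}$$

For the mean terms, (6), (9) and (13) give
$$\langle\nabla_\beta^2\Lambda\rangle=-\tilde X^{*\top}\langle\operatorname{diag}\psi''(\eta)\rangle\tilde X^*-\Gamma^{*\top}Q^1\Gamma^*=-J_\beta+\tilde O(\delta N),$$
$$\langle\partial_j\nabla_\beta\Lambda\rangle=\Gamma^{*\top}\langle\nabla\partial_jq\rangle=\tilde O(\nu_j).$$
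By (6), (9) and the mean value theorem, replacing $v$ by $v^*$ changes $\langle\partial_jq\rangle$ by $\tilde O(\delta\nu_j)$ and changes $\langle\partial_j\partial_lq\rangle$ by $\tilde O(\delta(\nu_j\wedge\nu_l))$. Bound the covariances by (17) and Cauchy–Schwarz, using $\nu_j\le N/d$. This proves (14).

*Proof of (15).* At $\theta_0$, the conditional law of $v^*$ given $y$ is the posterior. Conditional Chebyshev therefore gives
$$|G(v^*,y)-\langle G\rangle|\lesssim(\operatorname{Var}G)^{1/2}\tag{18}$$
for any function $G$ of $(v,y)$ alone. Taking $G=\partial_jq$ and using (17) proves the first bound.

We cannot take $G=\nabla_\beta\Lambda$, because $\Gamma^*$ depends on $v^*$. Instead we integrate by parts against the vector field $\Gamma(v)$, one column at a time. Since $\langle\operatorname{div}\Gamma\rangle=\langle\Gamma^\top\nabla g\rangle$,
$$\nabla_\beta\ell=\langle X^\top\{y-\psi'(\eta)\}\rangle=\langle G\rangle+\langle G_0\rangle,$$
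where
$$G=\tilde X(v)^\top\{y-\psi'(\eta)\},\qquad G_0=\Gamma(v)^\top\nabla q(v)-\operatorname{div}\Gamma(v).$$
Differentiating the definition of $\Gamma$ gives
$$\nabla\Gamma=H_0^{-1}Z^\top\operatorname{diag}\{\psi'''(\eta)\tilde X\}Z.$$
By Lemma 4, $\|\Gamma\|+\|\nabla\Gamma\|\le Ce^{C\|v\|}\log^2N$ for every $v$. Two Gaussian integrations by parts under the prior give
$$\mathbb EG_0(v^*)^2=\mathbb E\big[\Gamma^\top Q\Gamma+\operatorname{tr}\{(\nabla\Gamma)^2\}\big]\le nN^{o(1)},$$
where we used $Q\Gamma=Q^1\Gamma$. Since $\langle G_0\rangle=\mathbb E[G_0(v^*)\mid y]$, it follows that $\langle G_0\rangle\lesssim\sqrt n\le\delta\sqrt N$.

By (13),
$$\nabla G=-Z^\top\operatorname{diag}\{\psi'''(\eta)\tilde X\}ZH_0^{-1}Z^\top\{y-\psi'(\eta)\}.$$
Lemma 4 and (11) give $\|D^{-1}\nabla G\|\lesssim e^{C\|v-v^*\|}(\delta+\|v-v^*\|)$. Hence $\operatorname{Var}G\lesssim N\delta^2$ by (9) and (16). Since $G(v^*,y)=S$, (18) completes the proof. ∎

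## 6. Proof of Theorem 2

Write $h=(h_\beta,h_\tau)=J^{1/2}(\theta-\theta_0)$.

**Expansion on $\Theta_N$.** The function $\ell^\circ$ depends on the independent variables $|v_r^{*\circ}|^2\sim\sigma_{0r}^2\chi^2_{n_r-1}$ and $\bar v_+^*\sim\mathcal N(\mu_0,V(\tau_0))$. The ratio $V(\tau)/V(\tau_0)$ is bounded above and below on $\mathcal T$, and tends to one as $\tau\to\tau_0$. The formula for $q^1$ therefore gives three facts.

- On bounded sets of $h_\tau$, we have $\ell^\circ(\tau)-\ell^\circ(\tau_0)=h_\tau^\top\zeta_\tau-|h_\tau|^2/2+o_p(1)$, where $\zeta_\tau$ is a function of $v^*$ and $\zeta_\tau\Rightarrow\mathcal N(0,I)$.
- Uniformly on $\mathcal T$, we have $-O_p(n)\le\ell^\circ(\tau)-\ell^\circ(\tau_0)\le O_p(1)-c|h_\tau|^2$.
- On any shrinking neighbourhood of $\tau_0$, we have $\partial_j\partial_l\ell^\circ=-J_{jl}+o_p(\nu_j\wedge\nu_l)$.

By (A3), the eigenvalues of $J_\beta/N$ and their reciprocals are $\tilde O(1)$. Given $v^*$, the vector $S$ has covariance $J_\beta$ and is a sum of $N$ independent centred terms with third absolute moments $\tilde O(1)$. Put $\zeta_\beta=J_\beta^{-1/2}S$. The conditional Lyapunov theorem gives $\zeta=(\zeta_\beta,\zeta_\tau)\Rightarrow\mathcal N(0,I)$.

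Taylor's theorem and Proposition 6 give, on all of $\Theta_N$,
$$\ell(\theta)-\ell(\theta_0)=\ell^\circ(\tau)-\ell^\circ(\tau_0)+h_\beta^\top\zeta_\beta-\tfrac12|h_\beta|^2+\tilde O(\delta)(|h|+|h|^2).\tag{19}$$
Consequently,
$$\ell(\theta)-\ell(\theta_0)\ \begin{cases}=h^\top\zeta-\frac12|h|^2+o_p(1)&\text{on bounded sets of }h,\\ \le O_p(1)-c|h|^2&\text{on }\Theta_N.\end{cases}\tag{20}$$

**Outside $\Theta_N$.** Let $\Pi(\theta)=-\min_vg+\min_vq_\tau$. This is concave in $\beta$, because $g$ is jointly convex in $(\beta,v)$. We have $\ell\le\Pi$ because $\nabla^2g\succeq Q$. Also,
$$\ell_1=\Pi-\tfrac12\log\det(Q^{-1}H)\le\Pi.$$
On $\Theta_N$, the matrix $Q^{-1}H$ has at most $Rn$ eigenvalues, each bounded by a power of $N$. With (10), this gives $\Pi-\ell\lesssim n$ there.

By (19), $|\Pi(\beta_0,\tau)-\ell(\theta_0)|\lesssim n$. On the sphere $|\beta-\beta_0|=\delta$, we have $n\sqrt d=N\delta^2\lesssim|h|^2$. Apply (20) on this sphere and then use concavity along rays. With probability tending to one,
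$$\max\{\ell(\theta),\ell_1(\theta)\}\le\ell(\theta_0)-nd^{1/4}|\beta-\beta_0|/\delta\qquad(\theta\notin\Theta_N).\tag{21}$$
Now $nd^{1/4}\ge N^{1/4}$ and $|\ell_1(\theta_0)-\ell(\theta_0)|\lesssim n/d$. So both $\hat\theta$ and $\tilde\theta_1$ exist and lie in $\Theta_N$ with probability tending to one.

**Part (a).** By (20), $J^{1/2}(\hat\theta-\theta_0)=\zeta+o_p(1)$, and the likelihood ratio statistic is $|\zeta|^2+o_p(1)$. The first line of (20) gives convergence of the unnormalized posterior of $h$ on bounded sets. The second line and (21) make its tails negligible, since $\det J$ is at most polynomial in $N$. This proves (a).

**Part (b).** By (10) and (20), every $\theta\in\Theta_N$ with $\ell_k(\theta)\ge\ell_k(\theta_0)$ satisfies $|h|^2\lesssim1+N/d^2$, and hence $|\beta-\beta_0|\lesssim d^{-1/2}$. This applies to $\tilde\theta_1$. The restricted domain of $\ell_k$ for $k\ge2$ therefore lies in $\Theta_N$ and contains $\theta_0$. So the same bound applies to $\tilde\beta_k$, which is an interior point.

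For coordinates of $\tau$, (10) and (14) give $\partial_j\ell_k=\partial_j\ell^\circ+o_p(\nu_j)$ uniformly. Since $\partial_\mu\ell^\circ=(\bar v_+^*-\mu)/V$, the first-order conditions on the box force $\tilde\mu_k\to\mu_0$. At $\tilde\theta_k$ we then have
$$n_r^{-1}\partial_{\sigma_r}\ell^\circ=(\sigma_{0r}^2-\sigma_r^2)/\sigma_r^3+o_p(1),$$
which forces consistency of each $\sigma_r$. Thus $\tilde\theta_k$ is interior.

Put $(\Delta\beta,\Delta\tau)=\tilde\theta_k-\hat\theta$ and $\mathcal E=\nabla_\theta(\ell_k-\ell)(\tilde\theta_k)$. Then $\mathcal E=\nabla_\theta\ell(\hat\theta)-\nabla_\theta\ell(\tilde\theta_k)$. Integrating the Hessian along the segment between the two estimators and using (14) gives
$$\begin{aligned}\{J_\beta+\tilde O(\delta N)\}\Delta\beta&=\mathcal E_\beta+\tilde O(n|\Delta\tau|),\\ J_{jj}\Delta\tau_j+o_p(\nu_j)|\Delta\tau|&=\mathcal E_j+\tilde O(\nu_j|\Delta\beta|).\end{aligned}\tag{22}$$
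By (10),
$$|\Delta\beta|\lesssim d^{-k-1}+|\Delta\tau|/d,\qquad|\Delta\tau|\lesssim d^{-k-1}+|\Delta\beta|.$$
Since $d\ge N^c$, these inequalities prove (b).

**Part (c).** The hypothesis implies $\sqrt{\nu_j}\,d^{-k-1}\le N^{-c/2}$ for every coordinate. By (10), uniformly on $\Theta_N$,
$$(\ell_k-\ell)(\theta)-(\ell_k-\ell)(\theta_0)=o_p(1)|h|.$$
So $\ell_k$ satisfies (20) with the same $\zeta$. Its tail is controlled by (21) when $k=1$, and its domain lies in $\Theta_N$ when $k\ge2$. The proof of (a) now gives the claims about the estimator and the posterior. Finally, the supremum of either function over any set containing $\theta_0$ is determined by points with $|h|=O_p(1)$. This gives the claim about likelihood ratios. ∎

## 7. Proof of Theorem 3

The assumptions imply $d\lesssim n$ and $d_i\asymp d$. Write $\psi_m$ for the vector $\psi^{(m)}(\hat\eta)$, and take products of vectors entrywise. Put
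$$\rho_i=1/H_{ii},\qquad\phi=Z\rho.$$

### 7.1 The leading error

Write $\tilde O_1(b)$ for a quantity that is $\tilde O(b)$ and whose derivatives $\partial_j$ are $\tilde O(\gamma_jb)$ on $\Theta_N$. These bounds multiply.

The off-diagonal part $M$ of $H$ has entries $\tilde O_1(1)$. This follows from the bound on joint occurrences, from (12), and from the off-diagonal bounds $Q^0_{ii'}=O(d/n)$ and $Q^1_{ii'},\,\partial_jQ^1_{ii'}=O(1/n)$. Also,
$$H^{-1}=\operatorname{diag}\rho-H^{-1}M\operatorname{diag}\rho.$$
Hence $K$ differs from $K^\circ=Z\operatorname{diag}(\rho)Z^\top$ by $\tilde O_1(d^{-2})$ entrywise. Both $K$ and $K^\circ$ are $\tilde O_1(1/d)$ entrywise and $\tilde O_1(1)$ in row-sum norm.

Replacing $K_{aa}$ by $\phi_a$, and $K_{ab}^3$ by $(K_{ab}^\circ)^3$, therefore changes (1) by $\tilde O_1(N/d^3)$. The entry $K_{ab}^\circ$ is the sum of $\rho_i$ over the levels shared by $a$ and $b$, and only $\tilde O(N)$ pairs $(a,b)$ share more than one level. Thus $E_1=E^\circ+\tilde O_1(N/d^3)$, where
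$$E^\circ=-\tfrac18\sum_a(\psi_4\phi^2)_a+\tfrac18(\psi_3\phi)^\top K(\psi_3\phi)+\tfrac1{12}\sum_i(Z^\top\psi_3)_i^2\rho_i^3.\tag{23}$$
By (10) with $k=2$,
$$\partial_j(\ell_1-\ell)=-\partial_jE^\circ+\tilde O(\nu_jd^{-3}).\tag{24}$$

### 7.2 The Poisson model

Here $\psi_2=\psi_3=\psi_4$. Put $\omega=Z^\top\psi_2$. We have $Z^\top(W-WKW)Z=Q-QH^{-1}Q$. Applying the shifting argument to $\rho$ gives
$$E^\circ=\tfrac1{12}\sum_i\omega_i^2\rho_i^3-\tfrac18\rho^\top Q^1\rho+\tfrac18\rho^\top Q^1H^{-1}Q^1\rho.$$
The derivatives of the last term are $\tilde O(n/d^3)$.

The shifting argument also gives $Q^0\hat v=0$, so the equation for the mode is $\omega=Y-\nabla q^1(\hat v)$. It follows that
$$\omega_i=Y_i+\tilde O(1),\qquad\omega_i\rho_i=1+\tilde O(1/d),\qquad\partial_j\omega=-(\nabla\partial_jq)(\hat v)+\tilde O(\gamma_j).$$
Hence $\nabla_\beta E^\circ\lesssim n/d^2$. For coordinates of $\tau$,
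$$\partial_jE^\circ=\tfrac1{12}\sum_i\rho_i^2\{(\nabla\partial_jq)_i(\hat v)-3\partial_jQ_{ii}\}-\tfrac18\rho^\top(\partial_jQ)\rho+\tilde O(n/d^3).\tag{25}$$

Let $\omega_i^*=\sum_{a\ni i}e^{\eta_a^*}$, summing over the observations at level $i$. By (9), $\rho_i\omega_i^*\to1$ uniformly. Jensen's inequality gives
$$(\omega_i^*)^{-2}\le d_i^{-3}\sum_{a\ni i}e^{-2\eta_a^*},\qquad\sum_i(\omega_i^*)^{-2}\ge n^3\Big(\sum_i\omega_i^*\Big)^{-2}.$$
The first inequality and Gaussian moment bounds give $\sum_i\rho_i^2(1+|v_i^*|)=O_p(n/d^2)$. We also have $|(\nabla\partial_jq)_i(\hat v)|\le C|v_i^*|+O_p(1)$ and $\|\partial_jQ\|\le C$. So (25) is $O_p(n/d^2)$. The second inequality and $\sum_i\omega_i^*=O_p(N)$ show that $\sum_i\rho_i^2$ has exact order $n/d^2$.

Now (22), (24) and Theorem 2(b) give $\Delta\beta\lesssim d^{-3}$, and then
$$\Delta\tau_j=-\partial_jE^\circ(\tilde\theta_1)/J_{jj}+o_p(d^{-2})=O_p(d^{-2}).$$
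For the intercept, $\partial_\mu Q=0$ and $(\nabla\partial_\mu q)_i=-1/(n_rV)$ on factor $r$. Substituting into (25) gives the stated formula.

Finally, $J_\beta^{1/2}\Delta\beta\lesssim\sqrt n\,d^{-5/2}$, while $\sqrt n\,|\Delta\tau|$ has exact order $\sqrt n\,d^{-2}$. This proves (a).

### 7.3 The logistic model

Write $u_i=\sigma z_i$, where the $z_i$ are independent standard normal variables and $\sigma\le1$. For an observation on the edge $ii'$, let $O^*(\sigma)$ denote a quantity bounded by
$$C\sigma e^{C(|z_i|+|z_{i'}|)}+\tilde O(\delta),$$
with $C$ independent of $\sigma$. For a quantity attached to one level $i$, omit $z_{i'}$. Below, $\mathbb E'$ integrates over an independent standard normal $z'$.

If $\Phi$ has at most exponential growth, truncation and Hoeffding's inequality give, uniformly in $i$,
$$\frac2d\sum_{i'\sim i}\Phi(z_i,z_{i'})=\mathbb E'\Phi(z_i,z')+\tilde O(\delta).\tag{26}$$
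In particular, averaging over the observations at a level preserves $O^*(\sigma)$. Define
$$w(z,z')=\sum_{x=\pm1}\psi''\{x\beta_0+\sigma(z+z')\},\qquad\bar w(z)=\mathbb E'w(z,z').$$
The function $\bar w$ is even, and $d\rho_i=2/\bar w(z_i)+\tilde O(\delta)$.

**Claim.** *Let $\alpha(x,z,z')$ have at most exponential growth, be symmetric in $(z,z')$, and be odd under a simultaneous sign change of its three arguments. Suppose that*
$$\Big|\sum_{x=\pm1}\alpha(x,z,z')\Big|\le C\sigma e^{C(|z|+|z'|)}.$$
*For small $\sigma$, the vector $\alpha_a=\alpha(x_a,z_i,z_{i'})$ satisfies $K\alpha=O^*(\sigma)$.*

To prove the claim, let $\bar\alpha(z)=\mathbb E'\sum_x\alpha(x,z,z')$, which is odd. The operator
$$Tf(z)=\mathbb E'[w(z,z')f(z')]/\bar w(z)$$
preserves odd functions. Since $|\log\{w(z,z')/w(z,0)\}|\le\sigma|z'|$ and odd functions have mean zero, it satisfies $\sup|Tf|\le C\sigma(\mathbb E'f^2)^{1/2}$ on them. A Neumann series therefore gives an odd solution of
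$$f+Tf=\bar\alpha/\bar w,\qquad|f(z)|\le C\sigma e^{C|z|}.$$
Let $\mathbf f=(f(z_i))_i$. By (9) and (26), $\|D^{-1}Z^\top(\alpha-WZ\mathbf f)\|\lesssim\delta$. Since $f$ has mean zero, $\|D^{-1}Q\mathbf f\|\lesssim d^{-1}+n^{-1/2}\lesssim\delta$. Now (8) gives $K\alpha=Z\mathbf f+\tilde O(\delta)$, which proves the claim.

Apply the claim to $\alpha=x\psi''(\eta^*)$ and to $\alpha=\psi'''(\eta^*)\{2/\bar w(z)+2/\bar w(z')\}$. Using (9), (26) and $\|K\|\lesssim1$, we obtain
$$\partial_\beta\hat\eta=x-KWx=x+O^*(\sigma),\qquad dK(\psi_3\phi)=O^*(\sigma),\qquad d^{-1}Z^\top\psi_3=O^*(\sigma).$$
We also have
$$\partial_\beta K=-K\operatorname{diag}(\psi_3\,\partial_\beta\hat\eta)K,\qquad\partial_\beta\rho=-\rho^2\,Z^\top(\psi_3\,\partial_\beta\hat\eta).$$
Every term in the derivative of the last two sums of (23) thus contains a factor $K(\psi_3\phi)$ or $Z^\top\psi_3$. Together these terms contribute $\{O(\sigma)+o_p(1)\}N/d^2$.

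For the first sum, put $b_m=\psi^{(m)}(\beta_0)$. Up to errors $O^*(\sigma)$,
$$\psi_4=b_4,\qquad\partial_\beta\psi_4=b_5,\qquad d\phi=2/b_2,\qquad d\,\partial_\beta\phi=-2b_3/b_2^2.$$
The logistic identity $\psi^{(4)}=\psi''-6(\psi'')^2$ now gives
$$\frac{d^2}N\partial_\beta E^\circ=-\frac{b_5}{2b_2^2}+\frac{b_3b_4}{b_2^3}+O(\sigma)+o_p(1)=\frac{b_3}{2b_2^2}+O(\sigma)+o_p(1).$$
Since $\beta_0\ne0$, we have $b_3\ne0$. So this quantity is bounded away from zero when $\sigma$ is small.

Finally, $J_\beta\le N/4$. Minimizing separately on each edge shows that $J_\beta$ is at least the sum, over edges, of the smaller of the two weights. By (26), this sum is at least $cN$ with probability tending to one. The first line of (22), together with (24), now shows that $|\Delta\beta|$ has exact order $d^{-2}$.

Hence $J_\beta^{1/2}|\Delta\beta|$ has exact order $(n/d^3)^{1/2}$. When this tends to zero, Theorem 2(b) also gives $\sqrt n\,|\Delta\tau|\to0$. This proves (b). ∎

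## 8. Scope

Theorem 1 applies to any design and any Gaussian prior that meet its hypotheses. Theorems 2 and 3 concern random intercepts. They do not cover bounded $d$, or covariates that are functions of the level of a single factor, which (A3) excludes. Sharpness is proved for the ordinary Laplace approximation, $k=1$.
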